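# Termwise exponential growth of cotangent homology for homomorphisms of finite flat dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\varphi\colon R\to S$ be a local homomorphism of finite flat dimension that is not complete intersection, and let $\ell$ be the residue field of $S$. Avramov proved that the André-Quillen homology $\mathrm D_n(S|R,\ell)$ is nonzero for infinitely many $n$, as conjectured by Quillen. Briggs and Iyengar proved that it is nonzero for every $n\ge2$. We show that its rank grows exponentially, term by term and in every characteristic. More precisely, the $n$th roots of the deviations of $\varphi$ converge to a number $\kappa>1$, and for each $\gamma<\kappa$ the rank of $\mathrm D_n(S|R,\ell)$ exceeds $\gamma^n$ for all large $n$. In residue characteristic zero the rate $\kappa$ is exact. In particular, the deviations of every local ring that is not a complete intersection have termwise exponential growth.

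## Table of Contents

Introduction
1. Growth theorems
2. Brackets in the homotopy Lie algebra
3. Growth of deviations
4. Cotangent homology in positive characteristic

## Introduction

The André-Quillen homology of a locally complete intersection (l.c.i.) homomorphism $\varphi\colon R\to S$ vanishes in degrees $n\ge2$. For maps locally of finite flat dimension, Quillen [18] conjectured that vanishing in all large degrees already forces the l.c.i. property. Avramov [5] proved this for arbitrary noetherian rings, and Briggs and Iyengar [9] showed that vanishing in one positive degree suffices. Thus a local map of finite flat dimension that is not complete intersection has cotangent homology in every degree $n\ge2$. Our subject is the size of that homology.

The known estimates concern the *deviations* $\varepsilon_n(\varphi)$, which count the variables in a minimal DG (= differential graded) model. In residue characteristic zero they are the ranks of cotangent homology. They do not vanish, by Halperin [15] and Avramov [5, (3.4)], and they grow exponentially along a subsequence whose indices increase geometrically [5, (3.10)]. Bounds valid in every large degree were obtained by Boocher, D'Alì, Grifo, Montaño, and Sammartano [7] for Golod rings and for certain Koszul algebras. That paper leaves the matter open even for rings defined by edge ideals.

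We prove that the limit $\kappa=\lim\varepsilon_n(\varphi)^{1/n}$ always exists, and that in all characteristics
$$\liminf_{n\to\infty}\,\bigl(\operatorname{rank}_\ell \mathrm D_n(S|R,\ell)\bigr)^{1/n}\ \ge\ \kappa\ >\ 1 .$$
Consequently, the vanishing hypothesis in Avramov's theorem can be replaced by a subexponential bound along *any* infinite set of degrees.

The argument has three parts. The first finds a finitely generated subalgebra of the homotopy Lie algebra that is large in every block of consecutive degrees of some fixed length. This is an algebraic counterpart of the asymptotic formula of Félix, Halperin, and Thomas [14] for the rational homotopy of finite complexes. Like their work (see also [13]), it rests on finite depth [6], [12]. We give a full proof, since we need both the subalgebra and the case of characteristic 2.

The second part passes from blocks to single degrees, a step that fails in topology. It makes quantitative the idea of Briggs [8] and of Briggs and Iyengar [9] that few cotangent classes can factor through a perfect complex. The length count involved resembles those of Ramras [19] and Kimura [16] for consecutive Betti numbers.

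The third part is needed in positive characteristic, where cotangent homology detects only a portion of the homotopy Lie algebra. We show that it detects a term of the derived series of each finitely generated subalgebra.

Quillen's second conjecture, which assumes nothing on the flat dimension of $\varphi$, is not addressed here; Schürg [20] has recently given a proof in positive characteristic. In positive residue characteristic we obtain only a lower bound for the growth rate of cotangent homology.

## 1. Growth theorems

In this section $\varphi\colon(R,\mathfrak m,k)\to(S,\mathfrak n,\ell)$ denotes a local homomorphism of noetherian local rings. Unless stated otherwise, ranks are taken over $\ell$.

We use the terminology of [5]. Choose a Cohen factorization $R\to R'\xrightarrow{\varphi'}\widehat S$. The map $\varphi$ is *c.i. at* $\mathfrak n$ if $\operatorname{Ker}\varphi'$ is generated by a regular sequence. Let $R'[Y]$ be a minimal model of $\widehat S$ over $R'$, with $Y_n$ the finite set of polynomial or exterior variables of degree $n\ge1$. Set
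$$\varepsilon_n(\varphi)=\operatorname{card}Y_{n-1}\ \ (n\ge3),\qquad d_n(\varphi)=\operatorname{rank}\mathrm D_n(S|R,\ell)\ \ (n\ge2),$$
$$\kappa(\varphi)=\limsup_{n\to\infty}\varepsilon_n(\varphi)^{1/n}.$$

(1.1) MAIN THEOREM. *Assume that $\operatorname{fd}_RS<\infty$ and that $\varphi$ is not c.i. at $\mathfrak n$. Then $1<\kappa(\varphi)<\infty$, and for each $\gamma$ with $1<\gamma<\kappa(\varphi)$ there is a number $c>0$ such that*
$$d_n(\varphi)\ge c\,\gamma^n\qquad\text{for all } n\ge2 .$$
*If $\operatorname{char}\ell=0$, then $\lim_{n}d_n(\varphi)^{1/n}=\kappa(\varphi)$.*

The theorem of Briggs and Iyengar enters the proof only to handle finitely many initial values of $n$. For deviations the rate is exact in all characteristics:

(1.2) THEOREM ON DEVIATIONS. *Under the same hypotheses, $\lim_n\varepsilon_n(\varphi)^{1/n}=\kappa(\varphi)$, and the sequence $\varepsilon_n(\varphi)\kappa(\varphi)^{-n}$ is bounded.*

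The first consequence strengthens Quillen's conjecture in the form [5, (1.3)].

(1.3) COROLLARY. *A homomorphism of noetherian rings $R\to S$ that is locally of finite flat dimension is l.c.i. if and only if*
$$\liminf_{n\to\infty}\bigl(\operatorname{rank}_{k(\mathfrak q)}\mathrm D_n(S|R,k(\mathfrak q))\bigr)^{1/n}\le1\qquad\text{for each }\mathfrak q\in\operatorname{Spec}S.$$

(1.4) COROLLARY. *If a noetherian local ring $(S,\mathfrak n,\ell)$ is not a complete intersection, then its deviations satisfy*
$$\lim_{n\to\infty}\varepsilon_n(S)^{1/n}=\limsup_{n\to\infty}\bigl(\operatorname{rank}\operatorname{Tor}^S_n(\ell,\ell)\bigr)^{1/n}>1 .$$

Theorem (1.2) is proved in Section 3, and the remaining statements at the end of Section 4. We first fix the setting.

(1.5) *Reduction and notation.* By [5, (1.7), (3.5)], replacing $\varphi$ with $\varphi'$ preserves our hypotheses and the numbers defined above. So from now on $\varphi$ is surjective, $\operatorname{pd}_RS$ is finite, and $\varphi$ is not c.i. Put
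$$A=R[Y],\qquad F=A\otimes_R\ell=\ell[Y],\qquad \ell[Y_{\ge n}]=F/(Y_{<n}).$$
The differential of $F$ is decomposable. For a graded vector space $V$ we write $V(t)$ for its Hilbert series, and $\preccurlyeq$ denotes coefficientwise inequality. The following facts are known.

(1) Since $\mathrm H(F)=\operatorname{Tor}^R(S,\ell)$ is bounded, there is a quasi-isomorphism $F\to C$ onto a DG algebra of finite rank with $C_0=\ell$.

(2) There is an integer $q\ge2$ such that, for all $n\ge1$, every product of $q$ classes of positive degree in $\mathrm H(\ell[Y_{\ge n}])$ is zero [5, (3.8)].

(3) There is an acyclic extension $F\langle X\rangle$ by exterior and divided power variables $x_y$, one for each $y\in Y$, with $\partial x_y\equiv y$ modulo products of elements of positive degree. It yields $T=\operatorname{Tor}^F(\ell,\ell)=\ell\langle X\rangle$; see [5, (3.7)] and its proof.

(4) The dual $U=\operatorname{Ext}_F(\ell,\ell)$ of the Hopf algebra $T$ is the enveloping algebra of the *homotopy Lie algebra* $\mathfrak g$, and the Poincaré-Birkhoff-Witt (PBW) theorem holds; see [1], [21], [3]. The space $\mathfrak g$ consists of the functionals that kill $1$, products of elements of positive degree, and higher divided powers. Thus $\mathfrak g^{n+1}=\operatorname{Hom}_\ell(\ell Y_n,\ell)$. Squares of odd elements of $\mathfrak g$ lie in $\mathfrak g$.

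(5) The number $\kappa=\kappa(\varphi)$ exceeds $1$ by [5, (3.10)]. It is finite because $T$ is the homology of the bar construction on $C$.

We set $\rho=1/\kappa$ and $g_n=\operatorname{rank}\mathfrak g^n$. By PBW, both $\mathfrak g(t)$ and $U(t)$ have radius of convergence $\rho$.

## 2. Brackets in the homotopy Lie algebra

The goal of this section is Proposition (2.4). We begin with an upper bound, obtained by inserting weights into the count in the proof of [5, (3.10)].

(2.1) LEMMA. *There is a number $B$ with $\sum_{i=n}^{2n}\operatorname{card}(Y_i)\rho^i\le B$ for all $n\ge1$. In particular, $g_n\le B\kappa^n$ and $\sum_{i\le n}g_i\rho^i\le B(1+\log_2n)$.*

*Proof.* Fix $0<t<\rho$ and set $\omega(n)=\sum_{i=n}^{2n}\operatorname{card}(Y_i)t^i$, so that $\omega(n)\to0$. Let $Z\subseteq\ell[Y_{\ge n}]$ be the span of the variables of degrees $n,\dots,2n$. These are cycles, because the differential is decomposable. For a variable $y$ of larger degree write
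$$\partial y\equiv\sum_{i\ge2}\alpha_i(y)\pmod{(Y_{>2n})},\qquad\alpha_i(y)\in Z^i .$$
If $\alpha_i(y)\ne0$, then $in+1\le|y|\le2in+1$.

By (1.5.2) the space $Z^q$ consists of boundaries. Modulo $(Y_{>2n})$, a monomial can have nonzero boundary only if exactly one of its factors lies in $Y_{>2n}$. Hence $Z^q\subseteq\sum_{i=2}^qZ^{q-i}\alpha_i(Y_{>2n})$, and so
$$Z^q(t)\le t^{-1}\sum_{i=2}^q\omega(n)^{q-i}\omega(in+1).$$
Each variable has weight $t^{|y|}\le1$. If $\omega(n)\ge2q$, then counting squarefree monomials gives $Z^q(t)\ge(\omega(n)/2)^q/q!$.

Set $B(t)=2^qq\,q!/t$. If $\omega(n)\ge B(t)$, the two estimates yield an $i\ge2$ with $\omega(in+1)\ge\omega(n)^i/B(t)\ge\omega(n)$. Iterating contradicts $\omega(n)\to0$. Thus $\omega(n)<B(t)$ for all $n$, and we let $t$ tend to $\rho$. □

Let $U$ act on its dual $T$ by $(uf)(w)=\pm f(wu)$. Elements of $\mathfrak g$ then act as derivations. The next lemma is the finiteness of depth [6], [12], in the form that we need.

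(2.2) LEMMA. $\operatorname{Tor}^U(\ell,T)\ne0$.

*Proof.* Let $\mathsf BC$ be the bar construction on $C$ and let $\Omega$ be its dual DG algebra. Thus $\mathrm H(\Omega)=U$ and $\mathrm H(\mathsf BC)=T$; the antipode makes the choice of sides immaterial. The twisted tensor product $C^\vee\otimes_\tau\Omega$ is a semifree resolution of $\ell$ over $\Omega$, where $C^\vee$ is the dual of $C$. Therefore
$$\mathrm H(\ell\otimes^{\mathbf L}_\Omega\mathsf BC)=\mathrm H(C^\vee\otimes_\tau\mathsf BC)=\operatorname{Tor}^C(C^\vee,\ell).$$
This is nonzero, since the lowest homology of $C^\vee$ survives in it. The Eilenberg-Moore spectral sequence with second page $\operatorname{Tor}^U(\ell,T)$ converges to the left-hand side, because the filtration by bar length is exhaustive and bounded below. □

For $s\ge1$ let $\mathfrak e(s)$ be the span of all iterated brackets of elements of $\mathfrak g^{\le s}$. It is spanned by the nested brackets $[x_1,[x_2,\dots,x_a]]$ with $x_i\in\mathfrak g^{\le s}$ and $a\ge1$. Adjoining the squares of a homogeneous basis of its odd part gives the smallest subalgebra $\mathfrak h(s)\supseteq\mathfrak g^{\le s}$ that is closed under squares of odd elements. The two differ only in characteristic 2.

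(2.3) LEMMA. *There are positive integers $r$ and $b$ with the following property. Let $m>r$, and let $V\subseteq\mathfrak g^m$ be a subspace of rank $v\ge b$ with $V\cap\mathfrak h(r)=0$. Then for some $n$ with $2m<n\le2m+r$, the component of degree $n$ of $[V,[V,\mathfrak g^{\le r}]]$ has rank at least $v^2/b$.*

*Proof.* The bar complex $\mathbb B=\bigoplus_{a}\overline U^{\otimes a}\otimes T$, where $\overline U$ is the augmentation ideal, computes $\operatorname{Tor}^U(\ell,T)$. By (2.2) it contains a homogeneous cycle $z$ that is not a boundary. Choose $r$ and $c\ge1$ so that $z$ is a finite sum of terms $[u_1|\cdots|u_a]f$ of the following form: $|f|\le r$, each $u_i$ is a product of homogeneous elements of $G=\mathfrak g^{\le r}$, and the term has at most $c$ such factors altogether. Set $j=c+1$.

Each $x\in\mathfrak g$ defines a chain map $\theta(x)$ of $\mathbb B$. It acts as a derivation, by commutators on the entries $u_i$ and by the given action on $f$. This map is null-homotopic: a homotopy is the signed sum of the insertions of $x$ in all positions.

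Let $V$ be as in the statement, and put $\mathfrak a=\mathfrak h(r)+\mathfrak g^{>m}$. This is a subalgebra with $V\cap\mathfrak a=0$ and $[V,\mathfrak a]\subseteq\mathfrak a$. Let $\mathbb B'\subseteq\mathbb B$ be the subcomplex with entries in $U\mathfrak a$, the enveloping algebra of $\mathfrak a$. Let $T'\subseteq T$ be the subspace killed by $\mathfrak a$; it is dual to $U/(U\cdot\mathfrak a)$. Then $z\in\mathbb B'$, and $V$ preserves both $\mathbb B'$ and $T'$.

Multiplying the coefficient $f$ on the right by an element $h\in T'$ is a chain map of $\mathbb B'$. So for a cycle $z'\in\mathbb B'$ and $x\in V$, the element
$$\theta(x)(z'h)=(\theta(x)z')h\pm z'(xh)$$
is a boundary in $\mathbb B$. Let $x_1,\dots,x_v$ be a basis of $V$. For $I=\{i_1<\dots<i_j\}$ write $\theta_I=\theta(x_{i_1})\cdots\theta(x_{i_j})$ and $x_I=x_{i_j}\cdots x_{i_1}$. Iterating the preceding relation, we get for $h\in T'$ of degree $jm$
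$$\operatorname{cls}\bigl((\theta_Iz)h\bigr)=\pm h(x_I)\operatorname{cls}(z)\quad\text{in }\mathrm H(\mathbb B).$$
By PBW the $x_I$ are linearly independent in $U/(U\cdot\mathfrak a)$, so the scalars $h(x_I)$ can be prescribed freely. Hence the $\binom vj$ chains $\theta_Iz$ are linearly independent.

Now set $W_0=G$ and $W_{a+1}=[V,W_a]$. Since $m>r$, the space $V$ kills the coefficients $f$ occurring in $z$. Thus the $\theta_Iz$ lie in a sum of images of spaces $W_{a_1}\otimes\dots\otimes W_{a_e}$ with $e\le c$ and $\sum a_i=j$. The number of summands is bounded in terms of $z$ alone, and in each of them some $a_i$ is at least $2$. We have $\operatorname{rank}W_a\le v^a\operatorname{rank}G$ for all $a$, and $\operatorname{rank}W_a\le v^{a-2}\operatorname{rank}W_2$ for $a\ge2$. For $v\ge j$ it follows that
$$(v/j)^j\le\binom vj\le b'v^{j-2}\operatorname{rank}W_2 ,$$
with an integer $b'$ independent of $V$ and $m$. As $W_2$ is concentrated in degrees $2m+1,\dots,2m+r$, we may take $b=rb'j^j$. □

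(2.4) PROPOSITION. *For each $\gamma$ with $1<\gamma<\kappa$ there is an integer $s\ge2$ such that $\mathfrak e=\mathfrak e(s)$ satisfies*
$$\max_{n\le i<n+s}\operatorname{rank}\mathfrak e^i\ge\gamma^n\qquad\text{for all }n\gg0 .$$

*Proof.* For given $s$ and $n$ set $N=\bigoplus_{n\le i<n+s}\mathfrak e^i$. The degrees of the inner brackets of a nested bracket increase in steps of size at most $s$. Therefore

(2.4.1) $\mathfrak e^{\ge n}$ is spanned by the images of $N$ under products of operators $\operatorname{ad}x$ with $x\in\mathfrak e$.

Take $r$ and $b$ from (2.3). We distinguish two cases.

*Case 1: the series of $\mathfrak e(r)$ has radius of convergence $\rho$.* Take $s=r$; note that $r\ge2$, since $\mathfrak g^1=0$. Order a homogeneous basis of $\mathfrak e^{<n}$. Let $M$ be the span of the images of $N$ under ordered monomials in the corresponding operators $\operatorname{ad}x$, with repetitions allowed. Reordering the operators in (2.4.1) gives $\mathfrak e^{\ge n}=M+[\mathfrak e^{\ge n},\mathfrak e^{\ge n}]$. By induction on the degree, $M$ generates $\mathfrak e^{\ge n}$ under brackets. Hence
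$$\mathfrak e^{\ge n}(t)\preccurlyeq\sum_{a\ge1}\mu(t)^a,\qquad\text{where }\mu(t)=N(t)\prod_{i<n}(1-t^i)^{-g_i}.$$
If $\mu(\rho)<1$, then $\mathfrak e(t)$ converges at some $t>\rho$, contrary to assumption. So $\mu(\rho)\ge1$, and (2.1) gives
$$N(\rho)\ge\prod_{i<n}(1-\rho^i)^{g_i}\ge\exp\Bigl(-\frac{B(1+\log_2n)}{1-\rho}\Bigr).$$
The right-hand side is a constant times a power of $n$. Since $N(\rho)\le s\rho^n\max_{n\le i<n+s}\operatorname{rank}\mathfrak e^i$, the assertion follows.

*Case 2: the series of $\mathfrak e(r)$ has a larger radius of convergence.* The same is then true of $\mathfrak h(r)$, because the added squares contribute at most $g_{n/2}$ in degree $n$. Choose $1<\delta<\kappa<\eta$ such that $\delta^2/\eta>\gamma$ and $\operatorname{rank}\mathfrak h(r)^m\le\delta^m$ for $m\gg0$. Put $a=4b\delta^r$. Choose $s>r$ such that $g_s\ge a\delta^s$ and the bound on $\mathfrak h(r)^m$ holds for all $m\ge s$.

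We construct integers $m_0=s,m_1,m_2,\dots$ with
$$\operatorname{rank}\mathfrak e^{m_j}\ge a\delta^{m_j}\qquad\text{and}\qquad2m_j<m_{j+1}\le2m_j+r .$$
Given $m_j$, let $V$ be a complement of $\mathfrak e^{m_j}\cap\mathfrak h(r)$ in $\mathfrak e^{m_j}$. Its rank is at least $a\delta^{m_j}/2\ge b$. Lemma (2.3) provides $m_{j+1}$ in the required range with
$$\operatorname{rank}\mathfrak e^{m_{j+1}}\ge a^2\delta^{2m_j}/4b=a\delta^{2m_j+r}\ge a\delta^{m_{j+1}}.$$

Given $n$, let $m$ be the least $m_j$ with $m_j\ge n+s$; then $m\le2n+2s+r$. There is a constant $c$ with $\operatorname{rank}U^i\le c\eta^i$ for all $i$, so (2.4.1) yields
$$\delta^m\le\operatorname{rank}\mathfrak e^m\le sc\,\eta^{m-n}\max_{n\le i<n+s}\operatorname{rank}\mathfrak e^i .$$
The maximum is therefore at least a positive constant times $(\delta^2/\eta)^n$. □

## 3. Growth of deviations

We now pass from blocks of degrees to single degrees. Let $\Lambda=S\otimes_A\Omega_{A|R}$. This is a minimal complex of free $S$-modules with basis $Y$, and $\operatorname{Hom}_S(\Lambda,-)=\operatorname{Der}_R(A,-)$ on complexes of $S$-modules. In particular,
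$$\operatorname{Ext}^n_S(\Lambda,\ell)=\operatorname{Hom}_\ell(\ell Y_n,\ell)=\mathfrak g^{n+1}.$$

(3.1) LEMMA. *Let $P$ be a complex of finite free $S$-modules concentrated in degrees $0,\dots,h$, and let $\pi\colon P\to\ell$ be a chain map. For $n>h$ the image of $\operatorname{Ext}^n_S(\Lambda,P)\to\operatorname{Ext}^n_S(\Lambda,\ell)$ has rank less than $q$.*

*Proof.* Since $A\to S$ is a surjective quasi-isomorphism, $P$ lifts, one basis element at a time, to a semifree DG $A$-module $\widetilde P$ with $S\otimes_A\widetilde P=P$. The coefficients of the differential of $\widetilde P$ have degree less than $n$. Hence there is an equality of complexes
$$\ell[Y_{\ge n}]\otimes_A\widetilde P=\ell[Y_{\ge n}]\otimes_\ell(\ell\otimes_SP),$$
and $\pi$ lifts to an $A$-linear chain map $\widetilde\pi\colon\widetilde P\to\ell[Y_{\ge n}]$.

As $\Omega_{A|R}$ is semifree over $A$, the map $\operatorname{Der}_R(A,\widetilde P)\to\operatorname{Der}_R(A,P)$ is a quasi-isomorphism. So a functional $\xi$ in the image comes from a chain derivation $A\to\widetilde P$ of degree $-n$. Its composition with $\widetilde\pi$ kills $\mathfrak mA$ and the ideal $(Y_{<n})$. It thus induces a chain derivation of $\ell[Y_{\ge n}]$ that agrees with $\xi$ on $Y_n$.

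If the image had rank at least $q$, we would obtain chain derivations $\vartheta_1,\dots,\vartheta_q$ and cycles $y_1,\dots,y_q\in\ell Y_n$ with $\vartheta_i(y_j)=\delta_{ij}$. Then $\vartheta_q\cdots\vartheta_1(y_1\cdots y_q)=\pm1$, so $y_1\cdots y_q$ is not a boundary. This contradicts (1.5.2). □

(3.2) LEMMA. *For each $i\ge1$ there exist $\pi\colon P\to\ell$ as in (3.1) and an integer $\lambda_i$ with the following property. For every bounded below complex $M$ of finite free $S$-modules and every $n$, the cokernel of $\operatorname{Ext}^n_S(M,P)\to\operatorname{Ext}^n_S(M,\ell)$ has rank at most $\lambda_i\operatorname{rank}_SM_{n+i}$.*

*Proof.* Let $G$ be a minimal free resolution of $\ell$ over $S$, and let $K$ be the Koszul complex on a set of generators of $\mathfrak n$. For $a\gg0$ the subcomplex $K'$ with $K'_j=\mathfrak n^{a-j}K_j$ is exact, by a lemma of Serre; see [4, §4.1]. Fix such an $a$ and set $P=G_{<i}\otimes_SK$, with its augmentation $\pi$. The maps
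$$G_{<i}\otimes_SS/\mathfrak n^a\longrightarrow G_{<i}\otimes_SK/K'\xleftarrow{\ \simeq\ }P$$
commute with the augmentations to $\ell$. Thus the augmentation of the left-hand complex factors through $\pi$ in the derived category.

The module $Z$ of chain maps $f\colon M\to G$ of degree $-n$ maps onto $\operatorname{Ext}^n_S(M,\ell)$. Let $Z'$ be the submodule defined by $f(M_{n+i})\subseteq\mathfrak n^aG_i$. For $f\in Z'$, the components of $f$ with values in $G_{<i}$ form a chain map $M\to G_{<i}\otimes_SS/\mathfrak n^a$. So the class of $f$ comes from $\operatorname{Ext}^n_S(M,P)$. Finally, $Z/Z'$ embeds in $\operatorname{Hom}_S(M_{n+i},G_i/\mathfrak n^aG_i)$, so we may take for $\lambda_i$ the length of $G_i/\mathfrak n^aG_i$. □

(3.3) PROPOSITION. *Let $M$ be a bounded below complex of finite free $S$-modules, and let $\iota\colon\Lambda\to M$ be a morphism in the derived category. For each $s\ge1$ there is a number $\lambda>0$ such that*
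$$\operatorname{rank}\operatorname{Im}\operatorname{Ext}^n_S(\iota,\ell)\le q+\lambda\operatorname{rank}_SM_{n+i}\qquad\text{for }1\le i\le s\text{ and }n\gg0 .$$

*Proof.* Given $i$, take $P$ from (3.2). The classes that come from $\operatorname{Ext}^n_S(M,P)$ form a subspace of codimension at most $\lambda_i\operatorname{rank}_SM_{n+i}$. Composition with $\iota$ sends them into the image of $\operatorname{Ext}^n_S(\Lambda,P)$, which has rank less than $q$ for $n\gg0$ by (3.1). □

*Proof of Theorem* (1.2). Boundedness is contained in (2.1). Let $1<\gamma<\kappa$ and take $s$ from (2.4). For each large $N$ there is an $n$ with $N-s\le n<N$ and $g_{n+1}\ge\gamma^{N-s}$. Applying (3.3) to the identity of $\Lambda$, with $i=N-n$, we get
$$\gamma^{N-s}\le q+\lambda\,\varepsilon_{N+1}(\varphi).$$
Thus $\liminf\varepsilon_N(\varphi)^{1/N}\ge\gamma$ for every $\gamma<\kappa$. □

## 4. Cotangent homology in positive characteristic

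Until the final proofs we assume that $\operatorname{char}\ell=p>0$. Our task is to show that cotangent homology detects almost all of $\mathfrak e(s)$.

(4.1) *The comparison map.* We use the constructions in the proof of [5, (4.2)]. Let $\mathcal S$ be a free simplicial resolution of the $R$-algebra $S$ with $\mathcal S_0=R$. Choose a quasi-isomorphism of DG algebras $A\to\mathrm N\mathcal S$, where $\mathrm N$ denotes normalization. Composing it with the universal derivation gives a chain derivation $A\to\mathrm L(S|R)$, and hence a morphism
$$\iota\colon\Lambda\longrightarrow\mathrm L(S|R).$$
Let $\mathfrak j^{n+1}\subseteq\mathfrak g^{n+1}$ be the image of $\operatorname{Ext}^n_S(\iota,\ell)$.

Set $\mathcal F=\mathcal S\otimes_R\ell$. Let $\mathcal A$ be a free simplicial resolution of $\ell$ over $\mathcal F$, with new variables in degrees $\ge2$, and put $\mathcal G=\mathcal A\otimes_{\mathcal F}\ell$. A morphism $F\langle X\rangle\to\mathrm N\mathcal A$ identifies $T$ with the homotopy algebra $\pi(\mathcal G)$.

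The algebra $\mathcal G$ is the suspension of $\mathcal F$ in the homotopy category of augmented simplicial commutative $\ell$-algebras, so it is a cogroup there. Its comultiplication induces the coproduct of $T$, since both come from the natural map $\ell\otimes^{\mathbf L}_{\mathcal F}\ell\to\ell\otimes^{\mathbf L}_{\mathcal F}\ell\otimes^{\mathbf L}_{\mathcal F}\ell$. As $\mathcal G$ is cofibrant, morphisms out of it in the homotopy category are represented by actual homomorphisms.

Let $I$ be the augmentation ideal of $\mathcal G$ and set $Q=I/I^2$, so that $I^i/I^{i+1}=\operatorname{Sym}^iQ$. Define
$$\mathfrak g_{(i)}=\{x\in\mathfrak g\mid x\text{ vanishes on the image of }\pi(I^{i+1})\to\pi(\mathcal G)\}.$$
Quillen's theorem [18, (6.12)] gives $\pi_n(I^i)=0$ for $n<i$. Therefore

(4.1.1) $\mathfrak g^{\le s}\subseteq\mathfrak g_{(s)}$.

The indecomposables of $\mathcal F$, $\mathcal A$, and $\mathcal G$ form a short exact sequence with acyclic middle term. Its connecting map is an isomorphism $\pi_{n+1}(Q)\cong\mathrm D_n(S|R,\ell)$. By (1.5.3) it takes the class of $x_y$ to the class of $\iota(y)$. An element of $\mathfrak g_{(1)}$ factors through $\pi(I)\to\pi(Q)$ and is determined by its values on $X$. Hence

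(4.1.2) $\mathfrak g_{(1)}\subseteq\mathfrak j$.

For a simplicial vector space $V$, let $\mathrm P_i(V)$ be the image of the product map $\pi(V)^{\otimes i}\to\pi(\operatorname{Sym}^iV)$. The next lemma is a form of the known vanishing of higher divided powers on products, due to Bousfield and Dwyer (see [11] for $p=2$). We include a proof that covers all primes.

(4.2) LEMMA. *If $\pi_0(V)=0=\pi_0(W)$, then the natural map*
$$\chi\colon\operatorname{Sym}^i(V\otimes W)\to\operatorname{Sym}^iV\otimes\operatorname{Sym}^iW$$
*has image contained in $\mathrm P_i(V)\otimes\mathrm P_i(W)$ on homotopy.*

*Proof.* Functors applied dimensionwise preserve homotopies [10]. So we may take $V$ and $W$ to be direct sums of the reduced chains on spheres of positive dimension. The maps $\chi$ assemble into a homomorphism of algebras, so the Künneth formula reduces us to one sphere $X$ for $V$ and one sphere $X'$ for $W$. For $i<p$ we have $\mathrm P_i=\pi(\operatorname{Sym}^i)$, and there is nothing to prove. For $i\ge p$ we show that
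$$(X\wedge X')^{\wedge i}/\Sigma_i\longrightarrow(X^{\wedge i}/\Sigma_i)\wedge(X'^{\wedge i}/\Sigma_i)$$
is zero in reduced homology with coefficients in $\ell$.

By transfer we may replace $\Sigma_i$ with a Sylow $p$-subgroup. This is a nontrivial product of iterated wreath products of the cyclic group $C_p$. Write $\mathrm Z(X)=X^{\wedge p}/C_p$. The new map is a smash product of maps $\mathrm Z^e(X\wedge X')\to\mathrm Z^eX\wedge\mathrm Z^eX'$, with $e\ge1$ for at least one factor. Such a factor passes through $\mathrm Z^{e-1}(\psi)$, where
$$\psi\colon\mathrm Z(X\wedge X')\to\mathrm ZX\wedge\mathrm ZX' .$$
By [10] again, it suffices to show that $\psi$ is zero in homology.

Let $E$ be a contractible free $C_p$-complex and $\widetilde E$ its unreduced suspension. There is a cofiber sequence
$$(X^{\wedge p}\wedge E_+)/C_p\longrightarrow\mathrm ZX\longrightarrow\mathrm Z'X:=(X^{\wedge p}\wedge\widetilde E)/C_p .$$
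Let $a=\dim X$. The first space has no homology below degree $pa$, and in that degree its homology is generated by the fundamental class of $X^{\wedge p}$. The second space has dimension $pa$. The fundamental class maps to zero in it, because $C_p$ permutes the top cells freely. Thus $\mathrm ZX\to\mathrm Z'X$ is injective in homology, and likewise for $X'$.

The composition of $\psi$ with $\mathrm ZX\wedge\mathrm ZX'\to\mathrm Z'X\wedge\mathrm Z'X'$ factors through the map $\mathrm Z'(X\wedge X')\to\mathrm Z'X\wedge\mathrm Z'X'$ induced by the diagonal of $\widetilde E$. The group $C_p$ acts freely on $X^{\wedge p}$ away from the diagonal, and $\widetilde E$ is contractible. So $X\wedge(\widetilde E/C_p)\to\mathrm Z'X$ is a homology isomorphism, and similarly for $X'$ and $X\wedge X'$. Under these isomorphisms our map is induced by the reduced diagonal of $\widetilde E/C_p$. That diagonal is null, because $\widetilde E/C_p$ is a suspension. □

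(4.3) PROPOSITION. *For $i\ge2$ one has $[\mathfrak g_{(i)},\mathfrak g_{(i)}]\subseteq\mathfrak g_{(i-1)}$.*

*Proof.* Let $\sigma\colon\pi(I^i)\to\pi(\operatorname{Sym}^iQ)$ be the natural map. We view elements of $\mathfrak g$ also as functionals on $\pi(I^i)$.

*Claim.* Each $x\in\mathfrak g_{(i)}$ vanishes on $\sigma^{-1}(\mathrm P_i(Q))$.

Suppose that $\sigma(u)$ is the product of a tensor $a\in\pi(Q)^{\otimes i}$. Let $Z$ be the image of $\pi(I)\to\pi(Q)$, and choose an ordered homogeneous basis of $\pi(Q)$ that contains a basis of $Z$. In $\pi(\operatorname{Sym}Q)$ odd elements square to zero. Even elements of positive degree have zero $p$th powers, because they admit divided powers. So we may take $a$ to be a linear combination of ordered tensors of basis elements in which no odd element is repeated and no even element occurs $p$ or more times.

Consider the iterated comultiplication $\mathcal G\to\mathcal G^{\otimes i}$ followed by the projection onto $Q^{\otimes i}$. On homotopy it has image in $Z^{\otimes i}$. It kills $I^{i+1}$, and on $I^i/I^{i+1}$ it is the multilinear component of $\operatorname{Sym}^iQ\to\operatorname{Sym}^i(Q^{\oplus i})$. Here $Q\to Q^{\oplus i}$ is homotopic to the diagonal, by the counit axiom. Hence $u$ is sent to the symmetrization $\sum_{\tau\in\Sigma_i}\tau a$, which must therefore lie in $Z^{\otimes i}$.

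The ordered tensors allowed in $a$ have nonzero symmetrizations with pairwise disjoint supports. It follows that $a\in Z^{\otimes i}$. Lift $a$ to $\pi(I)^{\otimes i}$ and multiply, to get $u'\in\pi(I^i)$ with $\sigma(u')=\sigma(u)$. Now $x$ kills $u'$, which is a sum of products. It also kills $u-u'$, which comes from $\pi(I^{i+1})$. This proves the claim.

Let $c\colon\mathcal G\to\mathcal G\otimes\mathcal G$ represent the commutator of the two inclusions in the group of homotopy classes $[\mathcal G,\mathcal G\otimes\mathcal G]$. It becomes null after composition with $\mathcal G\otimes\mathcal G\to\mathcal G\times_\ell\mathcal G$. That map is surjective, hence a fibration, and has kernel $I\otimes I$. So we may assume $c(I)\subseteq I\otimes I$.

The dual of $\pi(c)$ is the Hopf algebra commutator
$$u\otimes u'\mapsto\sum\pm\,u_{(1)}u'_{(1)}\mathsf s(u_{(2)})\mathsf s(u'_{(2)}),$$
where $\mathsf s$ is the antipode. For $x,x'\in\mathfrak g$, which are primitive, this gives $(x\otimes x')\circ\pi(c)=\pm[x,x']$.

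We have $c(I^j)\subseteq I^j\otimes I^j$ for all $j$. The induced map $\operatorname{Sym}^iQ\to\operatorname{Sym}^iQ\otimes\operatorname{Sym}^iQ$ is $\chi\circ\operatorname{Sym}^i(\bar c)$, where $\bar c\colon Q\to Q\otimes Q$ is induced by $c$. By (4.2), its image on homotopy lies in $\mathrm P_i(Q)\otimes\mathrm P_i(Q)$.

Let $x,x'\in\mathfrak g_{(i)}$. By the claim, their restrictions to $\pi(I^i)$ have the form $\bar x\sigma$ and $\bar x'\sigma$, with $\bar x$ and $\bar x'$ vanishing on $\mathrm P_i(Q)$. Consequently $[x,x']$ vanishes on $\pi(I^i)$. □

The last ingredient is the well-known subexponential growth of finitely generated solvable Lie algebras.

(4.4) LEMMA. *Let $\mathfrak e=\mathfrak e(s)$, and set $\mathfrak d_0=\mathfrak e$ and $\mathfrak d_{j+1}=[\mathfrak d_j,\mathfrak d_j]$. For each $j$ the Hilbert series of $\mathfrak e/\mathfrak d_j$ converges for $|t|<1$.*

*Proof.* The space $\mathfrak d_0/\mathfrak d_1$ has finite rank. Assume by induction that a graded complement $N$ of $\mathfrak d_{j+1}$ in $\mathfrak d_j$ has a series that converges for $|t|<1$.

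Since $N$ generates $\mathfrak d_j$ under brackets, $\mathfrak d_{j+1}$ is spanned by the images of $[N,N]$ under products of operators $\operatorname{ad}x$ with $x\in N$. These operators commute up to sign on $\mathfrak d_{j+1}/\mathfrak d_{j+2}$. Thus
$$(\mathfrak d_{j+1}/\mathfrak d_{j+2})(t)\preccurlyeq N(t)^2\prod_i(1-t^i)^{-\operatorname{rank}N^i},$$
and the right-hand side converges for $|t|<1$. □

We can now prove the remaining statements of Section 1.

*Proof of Theorem* (1.1). The bounds on $\kappa$ are in (1.5.5). The cotangent complex has finitely generated homology [2]. It is therefore isomorphic in the derived category to a minimal complex $M$ of finite free $S$-modules, and $\operatorname{rank}_SM_n=d_n(\varphi)$ for $n\ge2$.

If $\operatorname{char}\ell=0$, then $d_n(\varphi)=\varepsilon_{n+1}(\varphi)$ for $n\ge2$ by [5, (4.3)]. Theorem (1.2) gives $\lim d_n(\varphi)^{1/n}=\kappa$.

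Assume $\operatorname{char}\ell=p>0$. Let $1<\gamma<\kappa$, and take $s$ and $\mathfrak e$ from (2.4). By (4.3) the space $\mathfrak g_{(s)}$ is closed under brackets, so it contains $\mathfrak e$ by (4.1.1). Repeated use of (4.3), followed by (4.1.2), gives
$$\mathfrak d_{s-1}\subseteq\mathfrak g_{(1)}\subseteq\mathfrak j .$$
By (2.4) and (4.4), for each large $N$ there is an $n$ with $N-s\le n<N$ and $\operatorname{rank}\mathfrak j^{n+1}\ge\gamma^{N-s}/2$. Proposition (3.3), applied to $\iota$ with $i=N-n$, yields
$$\gamma^{N-s}/2\le q+\lambda\,d_N(\varphi).$$

In either characteristic we thus have $d_n(\varphi)\ge c\gamma^n$ for some $c>0$ and all $n\gg0$. If $d_n(\varphi)=0$ for some $n\ge2$, then $M_n=0$, and so $\mathrm D_n(S|R,-)=0$. By [9, Theorem A], a map locally of finite flat dimension with this property is l.c.i., which $\varphi$ is not. Hence the bound holds for all $n\ge2$ once $c$ is decreased. □

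*Proof of Corollaries* (1.3) *and* (1.4). An l.c.i. map has $\mathrm D_n(S|R,-)=0$ for $n\ge2$ by [5, (1.2)]. If the map is not l.c.i., then it fails to be c.i. at some prime $\mathfrak q$. André-Quillen homology localizes, so Theorem (1.1) shows that the lower limit at $\mathfrak q$ exceeds $1$.

For (1.4), let $\varphi\colon R\to\widehat S$ be a minimal Cohen presentation, with $R$ regular. Then $\varepsilon_n(\varphi)=\varepsilon_n(S)$ for $n\ge3$ by [4, §7.2], so (1.2) applies. The product formula
$$\sum_n\operatorname{rank}\operatorname{Tor}^S_n(\ell,\ell)\,t^n=\prod_{i\ge1}\frac{(1+t^{2i-1})^{\varepsilon_{2i-1}(S)}}{(1-t^{2i})^{\varepsilon_{2i}(S)}}$$
shows that this series has radius of convergence $1/\kappa(\varphi)$. □
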